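# Generic global regularity of wave maps. Large energy from $\mathbf R^{1+2}$ to spheres and Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wave maps from $\mathbf R^{1+2}$ to the sphere $S^m$ can blow up in finite time. We show that for $m\ge3$ this is exceptional: with no symmetry and no bound on the energy, the data with global solutions form a dense $G_\delta$ subset of the energy space. For any compact homogeneous target, the same holds below the least energy of a *stable* harmonic two-sphere. The proof aims an arbitrarily weak wave at one bubble of a singular solution, and shows that the bubble responds by emitting a definite amount of energy.

## 1. Introduction

### 1.1. Wave maps

Our subject is the large data problem for energy-critical wave maps into targets that allow singularities. Throughout, $M$ is a compact connected homogeneous Riemannian manifold of dimension $m$, isometrically embedded in $\mathbf R^d$. Greek indices are raised with $-dt^2+dx^2$, and we write $\Box=\partial^\alpha\partial_\alpha$ and $\partial=\nabla_{t,x}$. A *wave map* $\phi:I\times\mathbf R^2\to M$ solves
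$$\Box\phi=-F(\phi),\qquad F(\phi):=A(\phi)(\partial^\alpha\phi,\partial_\alpha\phi),\tag{1}$$
where $A$ is the (normal-valued) second fundamental form. The equation is invariant under translations, time reversal, Lorentz transformations and scaling. For the stress-energy tensor $\mathrm T$ and any Killing field $K$ of $M$,
$$\partial^\alpha \mathrm T_{\alpha\beta}=0,\qquad \partial^\alpha(K(\phi)\cdot\partial_\alpha\phi)=0.\tag{2}$$
In particular the scale-invariant energy $E(\phi)=\frac12\int|\partial\phi|^2dx$ is conserved.

Fix $p\in M$. The *energy space* $\mathcal H$ is the closed subset of $(p,0)+H^1\times L^2$ consisting of pairs $(\phi_0,\phi_1)$ with values in $TM$. We write $\phi[t]=(\phi(t),\partial_t\phi(t))$. Data are *classical* if they are smooth and constant outside a compact set.

A *soliton* is a finite energy wave map $Q(x-\ell t)$ with $|\ell|<1$. In its rest frame it is a real analytic harmonic map $S^2\to M$ [He], [SU]. It is *stable* if the second variation of this harmonic map is non-negative. Let $E_{\rm st}(M)$ be the infimum of the energies of non-constant stable harmonic maps $S^2\to M$, with $\inf\emptyset=\infty$.

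### 1.2. The generic regularity problem

Small energy wave maps are globally regular [T2], [Ta]. So are wave maps of any energy into hyperbolic spaces, by the programme of Tao that begins with [T3] and by Krieger and Schlag [KS] and Sterbenz and Tataru [ST1], [ST2]. For compact targets, the threshold theorem of [ST2] gives regularity below the least energy of a harmonic two-sphere. Lawrie and Oh [LO] doubled the threshold for degree zero maps into $S^2$.

Just above the least energy, blowup occurs for $S^2$ [KST], [RR] (see also [RS]), and hence for every $S^m$ with $m\geq 2$. Without symmetry, Grinis [Gr] described the bubbling inside the light cone for spheres, and Duyckaerts, Jia, Kenig and Merle [DJKM] described blowup at energies close to the threshold.

It is remarked in [T3] that positive curvature might bring difficulties like those caused by shrinking solitons in Ricci flow. Since regularity fails for some data, the natural replacement for the global regularity conjecture is the following.

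**Question 1.1.** For which targets are *generic* wave maps of arbitrary energy globally regular?

### 1.3. Main result

**Theorem 1.2.** *For every $T>0$, the data whose solution exists on $[-T,T]$ form an open dense subset of $\{E<E_{\rm st}(M)\}\subset\mathcal H$. Hence the data with global solutions form a dense $G_\delta$ subset of this set.*

One has $E_{\rm st}=\infty$ for $S^m$ with $m\ge3$ [Le], and for every compact irreducible symmetric space with $\pi_2=0$ [BRS]. This gives:

**Corollary 1.3.** *Let $M$ be $S^m$ with $m\ge3$, or a compact simple Lie group with a bi-invariant metric. Then the data that blow up in finite time are meagre in $\mathcal H$. For every $T$, the classical data whose solution is smooth on $[-T,T]$ are dense in $\mathcal H$.*

Here is the strategy. Suppose that an open set of data blows up. By Baire's theorem, the blowup time and the state at the blowup time are continuous on a residual subset. Take a solution $u$ with data in that subset.

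* Along a sequence of times, $u$ splits into solitons (Section 3).
* One of them is *exposed*: a wave arriving from a suitable direction meets it before meeting any other soliton, apart from larger ones on which it sits (Section 4).
* A thin wave of size $\delta$ passes through these larger solitons with only a rotation of its polarisation (Section 5).
* The wave excites an unstable mode, which grows to a size independent of $\delta$ and radiates (Section 6).

The radiation escapes the way the wave came in. It changes the state at the blowup time by an amount independent of $\delta$, which contradicts continuity (Section 7).

**Remark 1.4.** The idea that radiation from an unstable mode forces non-genericity is due to Jia, Liu, Schlag and Xu [JLSX], for a defocusing equation with a potential, where nothing concentrates. Destroying a singularity by an incoming perturbation is in the spirit of Christodoulou [Ch]. The role of stability parallels generic mean curvature flow [CM].

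**Remark 1.5.** We do not prove generic scattering, or density in the $C^\infty$ topology. For $S^2$ all harmonic spheres are stable, and Theorem 1.2 adds nothing to [ST2].

## 2. Basic theory

We write $f_k=P_kf$ for spatial Littlewood–Paley pieces, $B(r)$ for the disc $|x|<r$, and $(r,\omega)$ for polar coordinates. Angles are identified with unit vectors. Terms $o(1)$ tend to zero as $n\to\infty$ with the other parameters fixed. We pass to subsequences without comment.

We use the Cauchy theory of [T2] and [Ta], recalled in [ST1, §1] and [ST2, Theorem 1.1].

**(a)** There is $\varepsilon_0>0$ such that data in $\dot H^1\times L^2$ of norm at most $\varepsilon_0$ have global solutions, which are limits of classical ones. For $s<1$ close to $1$, these depend on the data in a Lipschitz way in $\dot H^s\times\dot H^{s-1}$.

**(b)** By finite speed of propagation, each datum in $\mathcal H$ has a unique maximal solution in $C((T_-,T_+);\mathcal H)$. The flow is continuous, $T_+$ is lower semicontinuous, and classical data are dense and keep their regularity. If $T_+<\infty$, there is a *singular point* $x_0$, at which the energy in $|x-x_0|<T_+-t$ stays $\gtrsim\varepsilon_0^2$.

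We localise data in two ways. Small energy data on a disc or annulus can be cut off to a constant along a circle of small angular energy. Alternatively, let $W=\{x_1>f(x_2)\}$ with $f$ 1-Lipschitz, and let $B$ be a disc centred on $\partial W$. Compose $\phi_0$ with the map that inverts the exterior of $B$ into $B$ and then reflects the complement of $W$ by $x_1\mapsto 2f(x_2)-x_1$. Extend $\phi_1|_{W\cap B}$ by zero. The new energy is bounded by a constant times the old energy on $W\cap3B$. We call the resulting solution the *model* on $W\cap B$. It agrees with $\phi$ on the domain of dependence of $W\cap B$.

**Lemma 2.1 (Weakly small perturbations).** *Let $u$ be a solution on a compact interval $I\ni t_0$. Suppose $v_n[t_0]\rightharpoonup u[t_0]$ and $\limsup\|\partial(v_n-u)(t_0)\|_2\le\delta\ll\varepsilon_0$. Then $v_n$ exists on $I$ for large $n$, and both properties hold at every $t\in I$.*

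*Proof.* Choose $r$ so that $u$ has energy $\ll\varepsilon_0^2$ on all discs of radius $10r$ at all times in $I$. Then $v_n$ exists for $|t-t_0|\le r$. On each such disc, cut off along a circle on which $v_n\to u$ uniformly, using one constant for all $n$. The cut-off data converge in $\dot H^s\times\dot H^{s-1}$, so (a) gives $v_n[t]\rightharpoonup u[t]$. Hence $\|\partial(v_n-u)(t)\|_2^2=2E(v_n)-2E(u)+o(1)$, and the right side is independent of $t$. Now iterate. ∎

The next statement is Tao's renormalisation [T2], in a form where the error is quadratic in the low frequencies. Fix a small $\sigma>0$.

**Proposition 2.2 (Renormalisation).** *Let $\psi$ be a classical wave map with $\|\partial\psi\|_2\le\varepsilon\ll1$, and put $c_k=\sum_j2^{-\sigma|j-k|}\|\partial\psi_j(t_0)\|_2$. There are matrix fields $U^k$ of frequency at most $2^{k-5}$, and free waves $\Psi_k$ of frequency $\sim2^k$, such that at all times*
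$$(U^k)^\dagger U^k=I+O(\varepsilon^2),\qquad\|\nabla P_jU^k\|_2\lesssim c_j,\qquad \|U^k-U^l\|_\infty\lesssim\sum_{k\le j\le l}c_j\quad(k\le l),$$
$$\|U^k\partial\psi_k-\partial\Psi_k\|_2\lesssim(\varepsilon^2+c_k)c_k.$$

Models are not classical. We apply this proposition to arbitrarily close classical approximations of them.

*Proof.* We use the translation-invariant spaces $S,N$ only through the following facts [ST1, Proposition 2.3]. The space $S$, normed by $\|f\|_\infty^2+\sum\|f_k\|_S^2$, is an algebra, and
$$\|\partial f_k\|_{L^\infty L^2}\lesssim\|f_k\|_S\lesssim\|\partial f_k(t_0)\|_2+\|\Box f_k\|_N.$$
Write $\mathcal Q(g,h)=\partial^\alpha g\,\partial_\alpha h$. For some $\vartheta\gg\sigma$, if $f,g,h$ (or their displayed pieces) have unit $S$ norm and $G_j,G_k$ have unit $N$ norm, then
$$\|P_k(f_ig_j)\|_S\lesssim2^{k-\max(i,j)},\qquad \|P_k(f_{<k+O(1)}G_k)\|_N\lesssim1,\qquad\|P_k(f_iG_j)\|_N\lesssim2^{-\vartheta(k-j)_+},\tag{3}$$
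$$\|P_k\mathcal Q(g_j,h_l)\|_N\lesssim2^{-\vartheta(\max(j,l)-k)},\tag{4}$$
$$\|P_k(f_i\mathcal Q(g_j,h_l))\|_N\lesssim2^{-\vartheta(\max(i,j,l)-k)}2^{-\vartheta(i-\min(j,l))_+}.\tag{5}$$
Let $\mathcal C$ be the class of $f$ with $\|f\|_\infty\lesssim1$ and $\|f_j\|_S\lesssim c_j$. By the envelope and Moser estimates of [Ta], it contains every smooth function of $\psi$.

By scaling take $k=0$. Sums in $j$ run over $j\le-100$. An *error* is a function of frequency $\sim1$ with $N$ norm $O((\varepsilon^2+c_0)c_0)$.

*Paralinearisation.* For $f,g,h\in\mathcal C$,
$$P_0(f\mathcal Q(g,h))=\sum_jf_{<j-10}\big(\mathcal Q(g_j,h_0)+\mathcal Q(h_j,g_0)\big)+\text{error}.\tag{6}$$
Indeed, the terms where both $g$ and $h$ have frequency $\gtrsim1$ are $O(c_0^2)$ by (3)–(5). If the lower of their frequencies is $2^j\ll1$, then by (5) the part $f_{\ge j-10}$ contributes $O(\sum c_j^2c_0+c_0^3)$ in total. In the rest, commuting $P_0$ past the low frequency factors costs $2^jc_jc_0$.

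Rescale (6) to frequency $2^j$ and multiply by a function $e$ of frequency $\sim1$. Using (3) for the error and (5) for the main terms,
$$\|e\,P_j(f\mathcal Q(g,h))\|_N\lesssim2^{\vartheta j}c_j\|e\|_S.\tag{7}$$

*Antisymmetry.* Let $a(X)=A(\psi)(X,\cdot)-A(\psi)(X,\cdot)^\dagger$ and $\mathcal A_j^\alpha=a_{<j-10}(\partial^\alpha\psi_j)$. We claim
$$\Box\psi_0=-2\sum_j\mathcal A_j^\alpha\partial_\alpha\psi_0+\text{error}.\tag{8}$$
By (6), it suffices to show that the transposed part is an error. By (5) we may replace $A^\dagger_{<j-10}$ in it by $A^\dagger_{<-100}$. Since $A$ is normal-valued, $A^\dagger\partial_\alpha\psi=0$. So $A^\dagger_{<-100}\partial_\alpha\psi_0$ equals $-P_0(A^\dagger_{\ge-100}\partial_\alpha\psi)$ plus a commutator involving $\nabla A_{<-100}$. After contraction with $\partial^\alpha\psi_j$, (5) gains $2^{\vartheta j}$ in the first term, and $2^i2^{-\vartheta(i-j)_+}$ in the part of the second containing $A_i$. Both sum to errors.

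*The gauge.* Put $B_j=a_{<j-10}(\psi_j)$ and $U=\prod_j(I+B_j)$, with $j$ increasing to the right. The product converges because $c_j$ is summable at $-\infty$ for classical data. As $B_j$ is antisymmetric, every partial product is orthogonal up to $O(\varepsilon^2)$. Appending the factor $I+B_l$ to a partial product $U'$ changes $P_kU'$ in $S$ by $O(2^{k-l}c_l\|U'\|_S)$ if $k\le l+O(1)$, and not at all otherwise. By induction all partial products lie in $\mathcal C$. This gives the bounds on $U$.

With the obvious notation for partial products,
$$\partial U=\sum_jU_{<j}\,\partial B_j\,U_{>j},\qquad \Box U=\sum_j\big(U_{<j}\Box B_j+2\mathcal Q(U_{<j},B_j)\big)U_{>j}.$$
In $(\Box U)\psi_0$, group all undifferentiated factors with $\psi_0$. Since $\Box\psi$ and $\Box a$ are sums of terms $f\mathcal Q(\psi,\psi)$, (5) and (7) show that $(\Box U)\psi_0$ is an error.

Next, each term of $(\partial^\alpha U-U\sum\mathcal A^\alpha_j)\partial_\alpha\psi_0$ is a bounded low frequency factor times $e_l\mathcal Q(f_i,\psi_0)$, where $l\ge i$, $f\in\mathcal C$, and $e_l$ is $\psi_l$ or $B_l$. By (5) these sum to $O(\varepsilon^2c_0)$. With (8), we conclude that $\Box(U\psi_0)$ is an error.

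Let $\Psi_0$ be the free wave with the data of $U\psi_0$ at $t_0$. Since $\|(\partial U)\psi_0\|_2\lesssim c_0^2$, the proposition follows. ∎

## 3. Bubbling at a singular point

**Proposition 3.1.** *Let $u$ blow up at $T=T_+<\infty$, with singular point $x_0$. Then*
$$\mathcal E(\tau):=\sup_{T-\tau\le t<T}\int_{T-t<|x-x_0|<\tau}|\partial u|^2dx\to0\quad\text{as }\tau\to0.$$
*There are times $t_n\uparrow T$ and a finite non-empty family of non-constant solitons*
$$\Phi_n^j=Q^j\Big(\frac{x-x_n^j-\ell^j(t-t_n)}{\lambda_n^j}\Big),\qquad\lambda_n^j=o(T-t_n),\qquad \frac{x_0-x^j_n}{T-t_n}\to\ell^j,$$
*with the following properties.*

1. *For $i\ne j$, $\ \lambda_n^i/\lambda_n^j+\lambda_n^j/\lambda_n^i+|x_n^i-x_n^j|/\lambda_n^i\to\infty$.*
2. *$u(t_n,x_n^j+\lambda_n^j\,\cdot)\to Q^j$ in $L^2_{\rm loc}$.*
3. *$\|\partial u(t_n)-\sum_j\partial\Phi_n^j(t_n)\|_{L^2(|x-x_0|<\tau_n)}\to0$ whenever $\tau_n\to0$.*

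Steps 1 and 2 below follow [T3], [ST2] and [Gr]. For spheres, the conclusion of Step 4 is due to Grinis. Step 3 localises the small energy argument of [DJKM] by means of a Lorentz boost.

*Proof.* Translate and reverse time, so that the singularity is at the origin and $u$ lives on $t>0$. For $t<t_1$, the energy in $t<|x|<t+\tau$ is at most the same quantity at time $t_1$, plus the flux through the cone $|x|=t$ below $t_1$. Letting $\tau\to0$ and then $t_1\to0$ gives $\mathcal E(\tau)\to0$.

**Step 1: self-similar windows.** The Morawetz estimate [T3, Proposition 4.1], whose proof uses only the conservation of $\mathrm T$, states that
$$\int_{t_1}^{t_2}\int_{|x|\le2t}\Big|\partial_tu+\frac xt\cdot\nabla u\Big|^2\frac{dx\,dt}t\lesssim E(u)\sqrt{\log(t_2/t_1)}.$$
By pigeonholing, there are $r_n\to0$ such that $u_n=u(r_n\,\cdot)$ satisfies $(t\partial_t+x\cdot\nabla)u_n\to0$ in $L^2$ on compact subsets of $\{0<t,\ |x|\le t\}$. By local energy conservation, we may assume that the energy densities converge weakly to a measure $\mu_t$ for every $t>0$.

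**Step 2: the interior of the cone.** We use two results from [ST2, §§4–5]. A sequence of small energy wave maps, whose derivative along a smooth timelike vector field tends to zero in $L^2$, is locally precompact in $H^1_{t,x}$. A finite energy self-similar wave map in the open cone is constant.

Contract $\mathrm T$ with $\chi(x/t)(t^2-|x|^2)^{-1/2}(t\partial_t+x\cdot\nabla)$, where $\chi\in C_c^\infty(B(1))$. By Step 1 the divergence tends to zero. So, in the variable $x/t$, the measures $\mu_t$ are locally comparable to one fixed measure, and their atoms lie on rays $x=\ell t$.

Near a point carrying at most a small atom, the convergence is strong, so there is no atom at all. Thus there are finitely many rays, and $u_n$ converges strongly off them. The limit is self-similar, and its singularities on the rays are removable [SU]. Hence it is a constant $p_*$.

**Step 3: the boundary of the cone.** The flux through every cone $t-|x|=\text{const}$ is at most $E(u)$. Therefore the *good derivatives* $(\partial_t+\partial_r)u_n$ and $r^{-1}\partial_\omega u_n$ tend to zero in $L^2_{t,x}$ near $|x|=t$. There the limit of $\mathrm T(u_n)$ is a measure times $(1,\omega)\otimes(1,\omega)$, and by (2) this measure has the form $dt\,\nu(d\omega)$. We show that $\nu=0$.

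Suppose not. Repeated bisection gives a direction, say $\omega=0$, with $\nu([-\alpha,\alpha])\gtrsim\alpha$ for all small $\alpha$. For fixed $C>1$ it follows that $\nu([-C\alpha,C\alpha])\le C^2\nu([-\alpha,\alpha])$ along a sequence $\alpha\to0$.

Apply the boost that divides $\tan(\omega/2)$ by $\alpha$. It moves the rays towards $\omega=\pi$, and multiplies $\nu$ by a factor $\sim\alpha$ on the directions that land in $|\omega|\le2\pi/3$. So in the new frame
$$0<\varepsilon^2:=\nu(|\omega|\le2\pi/3)\lesssim\alpha,\qquad\nu(|\omega|\le1/400)\gtrsim\varepsilon^2,$$
with constants independent of $\alpha$. Fix $\alpha$ so that $\varepsilon$ is very small.

The new time slices contain points outside the cone where the old time is negative. To define $u_n$ there, replace it by a close classical approximation on $t\ge t_*$, with $t_*=t_*(n)$ tiny. Continue it backwards by (a) from the annulus $t_*<|x|<\tau/r_n$. On the new slices, its energy outside the cone and within $B(c_\alpha\tau/r_n)$ is $O_\alpha(\mathcal E(\tau))$. Fix $\tau$ so that this is $\ll\varepsilon^2$.

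We now work in the new frame. After changing $r_n$ by a bounded factor, the good derivatives tend to zero on the slice $t=1$ near the arc $|\omega|\le2\pi/3$. Put
$$W_t=\{x:\max_{|\omega|\le\pi/6}\omega\cdot x>t-\tfrac12\},\qquad W_t'=\{x:\max_{|\omega|\le\pi/6}\omega\cdot x>t-\tfrac14\}.$$
The set $W_1$ meets the unit circle in $|\omega|<\pi/2$. So the model $\psi$ of $u_n[1]$ on $W_1$, in a disc of radius $\sim_\alpha\tau/r_n$, has $\|\partial\psi\|_2\lesssim\varepsilon$.

Let $\Psi_k$ be given by Proposition 2.2. Let $\chi$ be a bump supported in $|x-e_1|<1/100$ and equal to $1$ on the disc of half that radius. Let $g_k$ be the free wave with data $\chi\Psi_k[1]$. Sums below run over $k\ge k_0$ with $k_0$ large, and we suppress errors $O(2^{-k_0})+o(1)$. Since $\partial\psi(1)\rightharpoonup0$ near $\operatorname{supp}\chi$, the conserved pairing satisfies
$$\sum_k\int\partial\Psi_k\cdot\partial g_k\,dx\gtrsim\varepsilon^2.\tag{9}$$

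We claim that the $g_k$ have total energy $O(\varepsilon^4)$ outside $W_t'$ for all $t\ge1$. This energy increases with $t$, so we may let $t\to\infty$. There are three parts to consider.

* The good derivatives of $(g_k)$ at time $1$ are $O(\varepsilon^2)$ in $\ell^2L^2$. Over $\operatorname{supp}\chi$, these derivatives form an elliptic system on the part of the characteristic set with velocity in $|\omega|\ge\pi/12$. So only $O(\varepsilon^4)$ of the energy travels in those directions.
* The fundamental solution is smooth inside its cone. Hence the energy in $|x-e_1|<t-21/20$ is bounded, uniformly in $t$, by the squared $H^{-1}\times H^{-2}$ norm of the data, which is $O(2^{-2k_0})$.
* All remaining points lie in $W_t'$ for large $t$.

This proves the claim. By (9), the $\Psi_k$ have total energy $\gtrsim\varepsilon^2$ in $W_t'\cap B(t+1)$. By Proposition 2.2, so does $\psi$ in $W_t\cap B(t+2)$.

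Take $t\sim_\alpha\tau/r_n$, within the range where $\psi=u_n$ on this set, and integrate over a dyadic interval of such $t$. In the original variables, the region lies in a fixed compact subset of $t>0$. Its part inside the cone has measure $o(1)$. Its part outside has average energy $O_\alpha(\mathcal E(\tau))\ll\varepsilon^2$. This is a contradiction, so $\nu=0$. In particular, there is at least one ray.

**Step 4: no energy is lost between bubbles.** Return to the original frame. Fix a ray and put $X=\partial_t+\ell\cdot\nabla$ and $\Lambda=I-\ell\otimes\ell$. By Steps 1 and 2, $Xu_n\to0$ in $L^2_{t,x}$ near the ray.

Let $\chi,\chi_1$ be cutoffs in $x-\ell t$, equal to $1$ near the ray, with $\chi_1=1$ on $\operatorname{supp}\chi$. For a Killing field $K$ set
$$b=\chi(u_n-p_*),\qquad a=K(p_*)+\chi_1(K(u_n)-K(p_*)),\qquad \mathcal J_\alpha=a\cdot\partial_\alpha b.$$
Then $Xa$, $Xb$ and $\partial^\alpha\mathcal J_\alpha$ tend to zero in $L^2_{t,x}$, the last by (2). Writing $\mathcal J$ for the spatial part,
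$$\operatorname{div}(\Lambda\mathcal J)=X\mathcal J_0-\ell\cdot\nabla(a\cdot Xb)+\partial^\alpha\mathcal J_\alpha=X\mathcal J_0+o_{L^2H^{-1}}(1).\tag{10}$$

Use an inhomogeneous Littlewood–Paley decomposition, and put $\mathcal J^k=P_k(a_{<k+l}\cdot\nabla b_{<k+l})$ for a large integer $l$. Bernstein's inequality gives
$$\sum_k\|P_k\mathcal J-\mathcal J^k\|_2^2\lesssim2^{-2l},\qquad\sum_k2^{-2k}\|X\mathcal J^k\|_2^2\lesssim_l\|Xa\|_2^2+\|Xb\|_2^2.$$
Apply $P_k$ to (10), pair with $2^{-2k}\operatorname{div}(\Lambda\mathcal J^k)$ times a cutoff in time, sum in $k$, and integrate $X$ by parts. The term where $X$ hits the cutoff is $o(1)$, because each $P_k\mathcal J_0$ tends to zero. We obtain $\|\operatorname{div}(\Lambda\mathcal J)\|^2_{L^2H^{-1}}\lesssim2^{-l}+o(1)$, with $l$ arbitrary.

We can therefore fix one time at which, for every ray and every $K$, we have $Xu_n\to0$ in $L^2$ near the ray and $\operatorname{div}(\Lambda\mathcal J)\to0$ in $H^{-1}$. By compact support, the latter also holds in $\dot H^{-1}$.

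Call a bounded sequence $G_n$ in $L^2$ *vanishing* if $\lambda_nG_n(x_n+\lambda_n\,\cdot)\rightharpoonup0$ for all $x_n,\lambda_n$. For such a sequence, $\int\mathcal J\cdot G_n\to0$. To see this, write $G_n=\Lambda\nabla f_n+\nabla^\perp g_n$. The first part contributes $o(1)$ by the choice of time. The second contributes $\pm\int g_n\,da\wedge db$, which is $O(\|g_n\|_{BMO})$ by [CLMS]. This tends to zero by Rellich's theorem, since $\nabla g_n$ is vanishing.

Now extract profiles from $\nabla b$ as in [Ge]: while the remainder $G_n$ is not vanishing, subtract a non-zero weak limit in a new frame $(x_n^j,\lambda_n^j)$. The frames satisfy (1) of the proposition. Each profile is $\nabla Q^j$ for a local limit $Q^j$ of $u_n$, and $\operatorname{div}(\Lambda K(Q^j)\cdot\nabla Q^j)=0$ for all $K$. Since Killing fields span $TM$, $Q^j(x-\ell t)$ is a soliton [He]. Solitons have energy bounded below, so the process stops.

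For the final remainder, $\|G_n\|_2^2=\int\chi\nabla u_n\cdot G_n+o(1)$. By homogeneity, $\nabla u_n=\sum_i(K_i(u_n)\cdot\nabla u_n)Y_i(u_n)$ for finitely many Killing fields $K_i$ and smooth $Y_i$. Each $Y_i(u_n)\cdot G_n$ is vanishing, again by Rellich's theorem. Hence $G_n\to0$ in $L^2$. Together with $Xu_n\to0$ and Steps 2 and 3, this proves the proposition. ∎

## 4. An exposed soliton

Keep the notation of Proposition 3.1. Call $j$ an *ancestor* of $i\ne j$ if $|x_n^i-x_n^j|+\lambda_n^i=O(\lambda_n^j)$. This is a strict partial order, and we call its minimal elements *leaves*. If neither of $i,j$ is an ancestor of the other, then $|x_n^i-x_n^j|\gg\lambda_n^i+\lambda_n^j$.

**Lemma 4.1.** *There are a leaf, labelled $0$, an open arc $\Gamma$ of directions and $c>0$ with the following property. Every $j\ne0$ that is not an ancestor of $0$ satisfies*
$$\omega\cdot(x_n^j-x_n^0)\le-c|x_n^j-x_n^0|\qquad\text{for all }\omega\in\Gamma.$$

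*Proof.* Choose $\omega_0$ not orthogonal to any limiting direction of the $x_n^i-x_n^j$. Let $0$ maximise $\omega_0\cdot x_n^i$ among leaves. Given $j$, take a leaf $i$ equal to $j$ or descended from it. Then $i\ne0$ and $|x_n^i-x_n^j|\lesssim\lambda^j_n\ll|x_n^j-x_n^0|$. So $x_n^j-x_n^0$ has the same limiting direction as $x_n^i-x_n^0$. Take $\Gamma$ to be a small arc around $\omega_0$. ∎

Put $\lambda_n=\lambda_n^0$ and $\phi_n(t,x)=u(t_n+\lambda_nt,x_n^0+\lambda_nx)$. The leaf and its ancestors have a common velocity $\ell$. After translating the profiles, they become
$$\Phi^j=Q^j((x-\ell t)/r^j),\qquad1=r^0\ll r^1\ll\dots\ll r^J,$$
where $r^j$ depends on $n$. Write $\Theta=\sum_j\Phi^j$ and $\Phi=\Phi^0$. From now on, constants may depend on these profiles.

For an arc $|\omega-\omega_*|\le\theta$ inside $\Gamma$ and $b\ge0$, define the *wedges*
$$W_t^b=\{x:\max_{|\omega-\omega_*|\le\theta}\omega\cdot x>|t|-b\},\qquad W_t=W_t^0.$$
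On $W^b_t$ we have $|\partial\Phi^j|\lesssim_b w_j:=r^j/(r^j+|x|)^2$ and $|\partial^2\Phi^j|\lesssim_b w_j/(r^j+|x|)$. For a solution $\phi$ put
$$D(\phi)=|\partial(\phi-\Theta)|^2+\sum_jw_j^2|\phi-\Phi^j|^2,\qquad w=\sum_jw_j.$$
The next lemma is a multi-scale form of Struwe's relative energy inequality [St]. Its constants do not depend on $\theta$.

**Lemma 4.2 (Relative energy).**

*(i) If $0\le t_1\le t_2$ or $t_2\le t_1\le0$, then*
$$\int_{W^b_{t_2}\cap B(\rho)}D(\phi)\lesssim_b\int_{W^b_{t_1}\cap B(\rho+|t_2|)}D(\phi)+o(1).$$

*(ii) If $\phi,\phi'$ agree outside $W_t\cap B(\rho)$ for $t_1\le t\le t_2\le0$, then*
$$\int_{W_{t_2}\cap B(\rho)}D(\phi')\lesssim\int_{W_{t_1}\cap B(\rho)}D(\phi')+\sup_t\int_{W_t\cap B(\rho)}D(\phi)+o(1).$$

*Proof.* Let $H=\phi-\Theta$ and $h^j=\phi-\Phi^j$. Since $F(\phi)\cdot\partial_t\phi=0$,
$$-\Box H\cdot\partial_tH=\sum_j(F(\phi)-F(\Phi^j))\cdot\partial_th^j+\sum_{i\ne j}F(\Phi^i)\cdot\partial_t\Phi^j.$$
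The $j$-th term of the first sum is $O(w_j|\partial h^j|^2+w_j^3|h^j|^2)$. Where $|\partial h^j|\le|\partial\Phi^j|$, this follows by expanding $F$. Elsewhere, use $F(\phi)\cdot\partial_th^j=-F(\phi)\cdot\partial_t\Phi^j$.

It follows that $\partial_tD=\operatorname{div}f+e$ with $|f|\le D$, where in the wedge
$$|e|\lesssim wD+\sum_{i\ne j}w_i^2w_j.$$
The last sum has spacetime integral $\lesssim\sum_{i\ne j}\int(1+|x|)w_jw_i^2\,dx=o(1)$. Also $\int\sup_{W_t^b}w\,dt\lesssim1$.

For (i), the boundary fluxes have the favourable sign, and Gronwall's inequality applies. For (ii), integrate the identity for $D(\phi')-D(\phi)$ over the whole plane and apply Gronwall's inequality again. Rough solutions are handled by approximation. ∎

By Lemma 4.1, the discarded solitons have energy $o(1)$ on $W_0^b$. Suppose $\lambda_nT_n\to0$ and $\lambda_nT_n\gg T-t_n$. Then (i) gives, for fixed $b$ and $L$,
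$$\sup_{-T_n\le t\le L}\int_{W_t^b\cap B(100T_n)}D(\phi_n)=o(1).\tag{11}$$

## 5. A propagation estimate

Let $v\in C_c^\infty(0,\infty)$ and $\beta\in C_c^\infty(-1,1)$ satisfy $\|v'\|_2=\|\beta\|_2=1$. The associated *beam* is
$$V=|x|^{-1/2}\,v(|x|-|t|)\ \theta^{-1/2}\beta((\omega-\omega_*)/\theta).$$
It is supported in $W_t$, within a shell of thickness $O(1)$. For $|t|\ge1/\theta$,
$$\|\partial_tV\|_2=1,\qquad\|\partial V\|_{H^1}\lesssim1,\qquad\|\Box V\|_2\lesssim_\theta t^{-2}.$$
Let $B$ be a disc of radius $C\theta|t|$ around $\operatorname{supp}V(t)$, or its intersection with $W_t$. If $\bar f$ is the mean of $f$ on $B$, the trace inequality gives
$$\|(f-\bar f)\partial V\|_2\lesssim\|\nabla f\|_{L^2(B)}.\tag{12}$$
The *amplitude* of $\phi$ along the beam is $a_V(t)=\int\partial(\phi-\Theta)\cdot\partial V\,dx\in\mathbf R^d$.

**Proposition 5.1.** *Fix $\beta$, finitely many $v$, and $\zeta>0$. Choose in turn $\theta$ small, $R$ large, $\delta$ small and $n$ large. Suppose that $\phi$ is a solution with*
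$$\int_{W_t\cap B(40t_*)}D(\phi)\le\delta^2\qquad\text{for }R\le t\le t_*.$$
*Then there is one orthogonal matrix $O$ such that $|a_V(t_*)-Oa_V(R)|\le\zeta\delta$ for each of the beams. If $t_*\le1/\delta$, one may take $O=I$. The same holds for negative times.*

*Proof.* For $t\le1/\delta$ we have $|\Box(\phi-\Theta)|\lesssim D+w_0D^{1/2}+o(1)$ on $\operatorname{supp}V$. Hence $|a_V'|\lesssim_\theta\delta^2t^{-1/2}+\delta t^{-2}+o(1)$, which integrates to $O_\theta(\delta^{3/2}+\delta/R)+o(1)$.

For $t\ge1/\delta$ we have $\|\partial\Theta\|_{L^2(\operatorname{supp}V)}\lesssim\delta^{3/2}+o(1)$. So we may work with $\tilde a=\int\partial\phi\cdot\partial V$ instead, and $\|\partial\phi\|_{L^2(\operatorname{supp}V)}\lesssim\delta$.

Let $\eta$ be small, with $\theta\le\eta$. Cut each range $[\delta r^j,r^j/\delta]$, $j\ge1$, into *short steps* whose endpoints have ratio $1+\eta$. The remaining intervals in $[1/\delta,t_*]$ are the *neck steps*. There are $O(\eta^{-1}\log(1/\delta))$ steps in all.

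For the $i$-th step $[t',t'']$, let $\psi$ be the model of $\phi[t']$ on $W_{t'}$ in the disc of radius $\rho$ centred at $t'\omega_*$. We take $\rho=100\eta t'$ for a short step and $\rho=10t''$ for a neck step. Then $\psi=\phi$ on $\operatorname{supp}V$ during the step. Put $\varepsilon_i=\rho\sup_{W_{t'}}w$ for a short step, and $\varepsilon_i=0$ for a neck step. Thus
$$\varepsilon_i\lesssim\eta,\qquad\sum_i\varepsilon_i\lesssim1.$$

At time $t'$ we have $\partial\psi=G+O_{L^2}(\delta)$. On a neck step $G=0$. On a short step $G$ comes from $\partial\Theta$ by reflection and inversion, so $\|G\|_2+\|G\|_{BV}\lesssim\varepsilon_i$ and $\|G\|_\infty\lesssim\varepsilon_i/\rho$. Hence Proposition 2.2 applies with $\varepsilon\lesssim\varepsilon_i+\delta$ and
$$c_k\lesssim\varepsilon_i\min(1,(2^k\rho)^{-\sigma})+c_k',\qquad\|c'\|_{\ell^2}\lesssim\delta.\tag{13}$$
In particular $c_0\lesssim\delta+o(1)$.

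Put $U=U^0$ and $\Psi=\sum_k\Psi_k$. Pairing with $\partial V$ gains a factor $2^{-k}$ at frequency $2^k\ge1$. It gains $2^{k/2}$ at frequency $2^k\le1$, because the shell is thin. Writing $U=U^k+(U^0-U^k)$ and summing in $k$, we get
$$\Big|\int(U\partial\psi-\partial\Psi)\cdot\partial V\Big|\lesssim(\varepsilon^2+c_0)c_0\lesssim(\varepsilon_i^2+\delta)\delta+o(1).$$
During the step, $\int\partial\Psi\cdot\partial V$ changes by $O_\theta(\varepsilon/t')=O_\theta(\delta^2)+o(1)$.

By (13), on a disc $B$ as in (12),
$$\|\nabla U\|_{L^2(B)}\lesssim\varepsilon_i(\theta/\eta)^\sigma+\delta.$$
So at each end of the step, (12) lets us replace $U$ by a constant orthogonal matrix that is independent of $v$. Altogether,
$$|\tilde a(t'')-O_i\tilde a(t')|\lesssim\delta\big(\varepsilon_i^2+\varepsilon_i(\theta/\eta)^\sigma\big)+C_\theta\delta^2+o(1)$$
with $O_i$ orthogonal. The sum over all steps is
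$$\lesssim\delta\big(\eta+(\theta/\eta)^\sigma+C_\theta\eta^{-1}\delta\log(1/\delta)\big)+o(1).$$
Choose $\eta,\theta,R,\delta,n$ in this order. ∎

## 6. Unstable modes

Assume now that $\Phi$ is unstable. Let $(\tilde t,\tilde x)$ be its rest frame, and let $\gamma=(1-|\ell|^2)^{-1/2}$. Then $\tilde t=t/\gamma-\ell\cdot\tilde x$.

A *Jacobi field* is a tangent solution of the linearised equation $\mathrm D_{\tilde t}^2\xi+H\xi=0$. Here $\mathrm D$ is the covariant derivative, and $H$ is the Jacobi operator on $L^2(\mathbf R^2)$. The essential spectrum of $H$ lies in $[0,\infty)$. Points have zero capacity, so instability on $S^2$ gives a lowest eigenvalue $-\mu^2<0$.

For $Y$ in the corresponding eigenspace, we call $e^{\mu\tilde t}Y(\tilde x)$ a *growing mode* and $e^{-\mu\tilde t}Y(\tilde x)$ a *decaying mode*. Put $\kappa=\mu/\gamma$ and $p_\infty=Q^0(\infty)$. The form
$$\Omega(\xi,Z)=\int(\mathrm D_t\xi\cdot Z-\xi\cdot\mathrm D_tZ)\,dx$$
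is conserved for Jacobi fields. Evaluating it in the rest frame shows that it puts the growing and decaying modes in duality.

**Lemma 6.1 (Far field).** *A non-zero growing mode satisfies, as $t\to+\infty$ with $|x|-|t|$ bounded,*
$$\xi=|x|^{-1/2}e^{-\kappa(\omega)(|x|-|t|)}\,(y(\omega)+o_{|t|\to\infty}(1)),$$
*and this expansion may be differentiated once. Here $\kappa(\omega)>0$ is continuous, and $y:S^1\to T_{p_\infty}M$ is real analytic and not identically zero. The same holds for decaying modes as $t\to-\infty$. In both cases $|\xi|+|\partial\xi|\lesssim\langle x\rangle^{-1/2}e^{-c(|x|-|t|)}$ for $|x|\ge|t|$.*

*Proof.* Since $|\tilde x|^2-\tilde t^2=|x|^2-t^2$, it suffices to treat the rest frame. In an orthonormal frame that is analytic at $\infty\in S^2$, the eigenvalue equation reads
$$\Delta Y-\mu^2Y=r^{-2}(b_1\partial_rY+b_2r^{-1}\partial_\omega Y+b_3Y)\qquad(r\ge R).$$
The $b_i$ are bounded and holomorphic in $\omega$ on a strip, and $Y(R,\cdot)$ is analytic.

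As in [AC], rotate the coefficients and the boundary value by a small complex angle $\alpha$. For $R$ large, the Lax–Milgram lemma gives a unique $H^1$ solution $Y_\alpha$, holomorphic in $\alpha$. For real $\alpha$ it equals $Y(r,\omega+\alpha)$.

The function $f=|Y_\alpha|$ obeys $\Delta f\ge\mu^2f-Cr^{-2}(f+|\nabla f|)$. For $C'$ large, $r^{-1/2}e^{-\mu r}(1-C'/r)$ is a supersolution far out. Hence $g=r^{1/2}Y$ is $O(e^{-\mu r})$ on a complex strip in $\omega$. Cauchy's estimates give $g''-\mu^2g=O(r^{-2}e^{-\mu r})$, where primes denote $\partial_r$. Therefore $e^{\mu r}g=y(\omega)+O(1/r)$ with $y$ holomorphic, and similarly for derivatives.

Suppose $y=0$. Repeating the last step on shrinking strips shows that $e^{\mu r}g$ and its derivatives decay faster than any power of $r$. Conjugating $\partial_r^2+r^{-2}\partial_\omega^2-\mu^2$ by $r^\tau e^{\mu r}$ gives
$$Pf=f''-2\Big(\mu+\frac\tau r\Big)f'+\Big(\frac{2\mu\tau}r+\frac{\tau^2+\tau}{r^2}\Big)f+\frac{\partial_\omega^2f}{r^2}.$$
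For rapidly decreasing $f$ supported in $r\ge R$, with measure $dr\,d\omega$,
$$-\int r^2f'\cdot Pf=\int(r+2\mu r^2+2\tau r)|f'|^2+\mu\tau|f|^2.$$
Pairing $Pf$ also with $-f/\tau$, we obtain
$$\int(r^2+\tau r)|f'|^2+\tau|f|^2+\frac{|\partial_\omega f|^2}{\tau r^2}\lesssim\int\frac{r^4|Pf|^2}{r^2+\tau r}.$$
Take $f=r^\tau e^{\mu r}\chi g$, where $\chi$ cuts off in $R\le r\le R+1$. Beyond the cutoff,
$$r^2|Pf|\lesssim(1+\tau/r)|f|+|f'|+r^{-1}|\partial_\omega f|,$$
and this is absorbed when $R$ and $\tau$ are large. Letting $\tau\to\infty$ gives $g=0$ for $r>R+1$. So $Y=0$ by analyticity. ∎

**Lemma 6.2 (Linear growth).** *There is $\kappa_1<\kappa$ with the following property. For each Jacobi field $Z$ with $C_c^\infty$ data at $t=0$, there is a decaying mode $\xi_Z$ such that, for $t\le0$,*
$$|Z|\lesssim e^{\kappa|t|},\qquad|Z-\xi_Z|+|\partial(Z-\xi_Z)|\lesssim e^{\kappa_1|t|}e^{-c(|x|-|t|)_+}.$$

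*Proof.* Outside the cone $|x|\le|t|+C$ we have $Z=0$, and Lemma 6.1 applies. Inside it, we have $\tilde t\le C'$, $|\tilde x|\le|\tilde t|+C'$ and $|\tilde t|\le|t|/\gamma+|\ell||\tilde x|$.

Decompose $Z$ spectrally. The spectrum above $-\epsilon^2$ contributes $O(e^{2\epsilon|\tilde t|})$ in every Sobolev norm. Each of the finitely many lower eigenvalues $-\mu_i^2$ contributes $O(e^{\mu_i(|\tilde t|-|\tilde x|)})$, by the barrier above. This is $O(e^{\mu_i|t|/\gamma})$. The growing mode at the lowest eigenvalue is bounded, and the decaying one is $\xi_Z$. Take $\epsilon$ small. ∎

Let $\Pi$ be the projection onto $T_\Phi M$, and put $\|h\|_*=\|\partial h\|_2+\|\langle x-\ell t\rangle^{-2}h\|_2$. In the position variable this is equivalent to the $H^1(S^2)$ norm. The next proof follows the scheme of Guo and Strauss [GS].

**Proposition 6.3 (Nonlinear instability).** *Fix $R$, $c>0$ and a decaying mode $\xi^-$. Suppose that for each small $\delta$ and all large $n$ we have a solution $\phi_n'$. Suppose that the data of $h=\phi_n'-\phi_n$ at time $-R$ are supported in $W_{-R}\cap B(3T_n)$ and satisfy*
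$$\|\partial h\|_2\lesssim\delta,\qquad|\Omega(\Pi h,\xi^-)|\ge c\delta.$$
*Then there are a non-zero growing mode $\Xi$ and a sequence $\delta\to0$ as follows. If $\delta_0$ is small and $\delta e^{\kappa L}=\delta_0$, then $\phi_n'$ exists up to time $L$ for large $n$, and*
$$\lim_{\delta_0\to0}\ \limsup_{\delta\to0}\ \limsup_{n\to\infty}\ \delta_0^{-1}\|h(L)-\delta\,\Xi(L)\|_*=0.$$

*Proof.* Write $N(t)=\|h(t)\|_*$ and $\xi=\Pi h$. By Poincaré's inequality, $N(-R)\lesssim\delta$. On a bounded time interval $h$ is supported in some $W_t^b$, where (11) applies.

*Energy.* With $X$ and $\Lambda$ as in Section 3, let
$$\mathcal B(f,g)=\int Xf\cdot Xg+\Lambda\nabla f\cdot\nabla g.$$
Then $\mathcal B(f,f)\sim\|\partial f\|_2^2$, and $\mathcal B(\phi,\phi)$ is conserved for wave maps. By (11),
$$\mathcal B(\phi_n,h)=\sum_j\int F(\Phi^j)\cdot h+o(1).$$
The terms with $j\ge1$ have time derivative $\int F(\Phi^j)\cdot Xh=o(1)$. Up to $o(1)$, the normal part of $h$ is $-\frac12A(\xi,\xi)+O(|h|^3)$. Subtracting the conservation laws for $\phi_n'$ and $\phi_n$ therefore gives
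$$\mathcal B(h,h)-\int F(\Phi)\cdot A(\Phi)(\xi,\xi)=O(\delta^2+N^3)+o(1).\tag{14}$$
Since $H^1(S^2)\subset L^2(S^2)$ is compact, there are finitely many tangent $f_i\in C_c^\infty$ such that, while $N$ is small,
$$N(t)\lesssim\delta+\sum_i\Big|\int\xi(t,x+\ell t)\cdot f_i(x)\,dx\Big|+o(1).\tag{15}$$

*Duality.* Expand (1) about $\Phi$, using that the normal part of $h$ is quadratic. This shows that $\xi$ solves the Jacobi equation up to an error $O(|\partial h|^2+\langle x-\ell t\rangle^{-4}|h|^2)$, plus $o(1)$ in the sense of distributions. The first error has $L^1_x$ norm $O(N^2)$.

Define a growing mode $\Xi_{\delta,n}$ by requiring $\delta\,\Xi_{\delta,n}$ and $\xi$ to have the same pairing with every decaying mode at time $-R$. By hypothesis these modes lie in a compact set not containing $0$. So we may assume that they converge to some $\Xi\ne0$ as $n\to\infty$ and then $\delta\to0$.

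Let $Z^t$ be the translate by $(t,\ell t)$ of a field $Z$ as in Lemma 6.2. That lemma gives, after increasing $\kappa_1<\kappa$ slightly,
$$|\Omega(\xi-\delta\,\Xi_{\delta,n},Z^t)(t)|\lesssim_Z\delta e^{\kappa_1t}+\int_{-R}^te^{\kappa(t-s)}N(s)^2ds+o(1).\tag{16}$$
By (15), (16) and a continuity argument, $N(t)\lesssim\delta e^{\kappa t}$ as long as the right side is small. A small $\|\partial h\|_2$ prevents concentration, so $\phi_n'$ exists up to time $L$.

*Convergence.* At $t=L$, the right side of (16) is $O(\delta e^{\kappa_1L}+\delta_0^2)+o(1)$. Hence $\delta_0^{-1}h[L]$, translated by $\ell L$, converges weakly to $\Xi[0]$ in the stated order of limits.

For a Jacobi field in place of $h$, the left side of (14) is the conserved second variation of $\mathcal B$. On $\Xi$ it is proportional to $e^{2\kappa t}$, so it vanishes. The integral in (14) is weakly continuous. Therefore $\delta_0^{-2}\mathcal B(h,h)\to\mathcal B(\Xi,\Xi)(0)$, and the convergence is strong. ∎

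## 7. Conclusion of the argument

We now prove Theorem 1.2. Openness follows from (b). By time reversal and Baire's theorem, it remains to show that $T_+$ cannot be finite on a non-empty open set $\mathcal U\subset\{E<E_{\rm st}\}$.

Suppose it is. For data in $\mathcal U$, the solution $u[t]$ is bounded in $\mathcal H$ and Lipschitz in $L^2\times H^{-2}$. So it has a weak limit $u^*$ as $t\uparrow T_+$. Both $T_+$ and $u^*$ are Borel functions of the data. A Borel map between Polish spaces is continuous on a dense $G_\delta$ set [Ke, 8.38]. Hence there is a dense set $\mathcal G\subset\mathcal U$ on which $T_+$ is continuous and $u^*$ is *norm* continuous.

Fix a solution $u$ with data in $\mathcal G$, and apply Sections 3 and 4 to it. The rest energy of $\Phi$ is at most $E(u)<E_{\rm st}$, so $\Phi$ is unstable. We will construct data in $\mathcal G$ that are arbitrarily close to those of $u$, but whose final states stay a fixed distance from $u^*$.

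### 7.1. The incoming wave

Fix a non-zero decaying mode $\xi^-$. By analyticity, there is $\omega_*\in\Gamma$ at which its far field is non-zero. Let $\hat y$ be the unit vector in the direction of $y(\omega_*)$.

Let $\zeta_0$ be small. Choose $\beta$ and $v_0$ so that $\beta$ and $v_0'$ are within $\zeta_0$, in $L^2$, of the normalised functions $1_{[-1,1]}$ and $e^{-\kappa(\omega_*)s}1_{s>0}$. Choose $v_1,\dots,v_m$ so that $v_0',\dots,v_m'$ are orthonormal. Call the beams $V_i$ and the amplitudes $a_i$. Fix a small $\zeta$, and take $\theta$ and $R$ from Proposition 5.1.

Take $T_n$ as in (11). By (11) and (12), there are points $p_n\in M$ with $\|(\phi_n-p_n)\partial V_i\|_2=o(1)$ at time $-T_n$. Let $e_1,\dots,e_m$ be an orthonormal basis of $T_{p_n}M$. For $z\in\mathbf R^m$ with $|z|\le2$, define $\phi_n'$ by keeping the position of $\phi_n$ at time $-T_n$ and adding to its velocity the tangential part of
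$$\delta\sum_{i=1}^m(z_i\,\partial_tV_0+\partial_tV_i)\,e_i.$$

Suppose for a moment that $\lambda_nT_n$ were a fixed positive number. In the original variables these perturbations would tend weakly to zero, uniformly in $z$ and the $e_i$, so Lemma 2.1 would apply backwards in time. We may therefore let $\lambda_nT_n\to0$ so slowly that $\phi_n'$ *comes from initial data within $O(\delta)$ of $u[0]$*.

For $-T_n\le t\le0$, the difference $h=\phi_n'-\phi_n$ is supported in $W_t\cap B(3T_n)$. By Lemma 4.2(ii) and (11),
$$\|\partial h\|_2^2+\int_{W_t\cap B(40T_n)}D(\phi_n')\lesssim\delta^2,$$
with a constant independent of the beams and of $\theta$. In particular $\phi_n'$ exists up to time $0$.

At time $-T_n$ we have $a_i=\delta e_i+o(1)$ for $i\ge1$, and $a_0=\delta\sum z_ie_i+o(1)$. By Proposition 5.1, at time $-R$,
$$a_i=\delta Oe_i+O(\zeta\delta)\quad(i\ge1),\qquad a_0=\sum_iz_ia_i+O(\zeta\delta).\tag{17}$$

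These vectors are nearly tangent to $M$ at $p_\infty$. Indeed, at time $-1/\delta$, Poincaré's inequality and (12) give $\|(\phi_n'-p_\infty)\partial V_i\|_2\lesssim_\theta\delta$, because $h$ vanishes off the wedge. Since $\partial\phi_n'$ is tangent at $\phi_n'$, the normal part of $a_i(-1/\delta)$ is $O_\theta(\delta^{3/2})$. Moreover $a_i(-R)=a_i(-1/\delta)+O(\zeta\delta)$. Thus $a_1/\delta,\dots,a_m/\delta$ are within $O(\zeta)$ of an orthonormal basis of $T_{p_\infty}M$.

The matrix $O$ may depend on $z$, so we choose $z$ by Brouwer's theorem. The continuous map $z\mapsto(\delta^{-1}a_i(-R)\cdot\hat y)_{i=1}^m$ takes values of length $1+O(\zeta)$. It therefore has a fixed point in $|z|\le2$. At the fixed point, (17) gives
$$a_0(-R)\cdot\hat y=\delta(1+O(\zeta)).$$

At time $-R$, $h$ vanishes on $B(R)$. Integrating by parts in $r$ and using Lemma 6.1,
$$\Omega(\Pi h,\xi^-)=\int_{W_{-R}}(\partial_t+\partial_r)h\cdot\xi^-+o_{R\to\infty}(\delta),$$
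$$a_0=\int(\partial_t+\partial_r)h\ \partial_tV_0+O_\theta(\delta/R)+o(1).$$
For $\theta$ small and $R$ large, the restriction of $\xi^-$ to $W_{-R}$ is $c\,\theta^{1/2}(\hat y\,\partial_tV_0+O_{L^2}(\zeta_0))$ with $c>0$. So if $\zeta_0$ and $\zeta$ were chosen small enough, then $|\Omega(\Pi h,\xi^-)|\gtrsim\theta^{1/2}\delta$. Proposition 6.3 now applies and provides a growing mode $\Xi\ne0$.

### 7.2. The outgoing wave

Choose a new $\omega_*\in\Gamma$ at which the far field of $\Xi$ is non-zero. Choose a new beam $V$ with $\int\beta\ne0$ and $\int v'(s)e^{-\kappa(\omega_*)s}ds\ne0$. For new parameters $\theta$ small and $R$ large, Lemma 6.1 gives
$$\int_{W_R}|\partial\Xi|^2+w_0^2|\Xi|^2\lesssim\theta,\qquad\Big|\int\partial\Xi(R)\cdot\partial V(R)\Big|\gtrsim\theta^{1/2}.$$
Fix $\theta$ and $R$ so that Proposition 5.1 also holds, with $\zeta$ small compared to these constants. Next fix $\delta_0$ small, and put $\delta_1=\theta^{1/2}\delta_0$. Then fix $\tau>0$ with $\mathcal E(200\tau)\le\delta_1^2$. None of these choices depends on $\delta$.

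Let $\delta e^{\kappa L}=\delta_0$, and translate $(L,\ell L)$ to the origin. This leaves $\Theta$ unchanged. By Proposition 6.3, applied at the old time $L+R$, the solution $\phi_n'$ exists up to the new time $R$. At that time, for $\delta$ small and $n$ large,
$$\int_{W_R\cap B(100\tau/\lambda_n)}D(\phi_n')\lesssim\delta_1^2,\qquad|a_V(R)|\gtrsim\delta_1.\tag{18}$$
Here the background $\phi_n$ is controlled by (11) inside $B(50T_n)$ and by $\mathcal E(200\tau)$ outside. The terms $w_jh$ with $j\ge1$ are controlled by Poincaré's inequality, since $h$ vanishes on a sector.

By continuity of the flow, (18) persists for a solution $\tilde u$ whose data lie in $\mathcal G$ and are sufficiently close to those of $\phi_n'$. These data are within $O(\delta)$ of $u[0]$. So for small $\delta$ we have $T_+(\tilde u)\le T+\tau$. In the rescaled variables, the blowup time $t_*$ of $\tilde u$ therefore satisfies $R<t_*\le2\tau/\lambda_n$.

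Lemma 4.2(i) propagates the first bound in (18) to all $t<t_*$. Proposition 5.1 then propagates the second. Passing to the weak limit at $t_*$, we get
$$\|\partial\tilde u^*-\partial\Theta\|_{L^2(W_{t_*}\cap B(2t_*))}\lesssim\delta_1,\qquad\|\partial\tilde u^*-\partial\Theta\|_{L^2(\operatorname{supp}V(t_*))}\gtrsim\delta_1.\tag{19}$$

We claim that $\|\partial\tilde u^*\|_{L^2(\Sigma_n)}\gtrsim\delta_1$ for some set $\Sigma_n$ whose measure in the original variables is $o(1)$.

If $t_*\ge1/\delta_0$, then $\|\partial\Theta\|_{L^2(\operatorname{supp}V)}\lesssim\delta_0^{3/2}+o(1)\ll\delta_1$. We take $\Sigma_n=\operatorname{supp}V(t_*)$.

If $t_*<1/\delta_0$, take $\Sigma_n=W_{t_*}\cap B(2t_*)$. On this set $\partial\Theta=\partial\Phi+o(1)$. A harmonic sphere is conformal and analytic, so $|\partial\Phi|\sim|x-\ell t|^{-k-1}$ near infinity for some $k\ge1$. Hence
$$\|\partial\Phi\|_{L^2(\operatorname{supp}V)}\lesssim R^{-1/2}\|\partial\Phi\|_{L^2(\Sigma_n)}\lesssim R^{-1/2}\big(\|\partial\tilde u^*\|_{L^2(\Sigma_n)}+\delta_1\big).$$
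Since $R$ is large, the claim follows from (19).

The fixed state $u^*$ has energy $o(1)$ on $\Sigma_n$. Therefore $\|\partial\tilde u^*-\partial u^*\|_2\gtrsim\delta_1$. But the data of $\tilde u$ lie in $\mathcal G$ within $O(\delta)$ of $u[0]$, and $\delta_1$ is independent of $\delta$. Letting $\delta\to0$ contradicts the continuity of the final state on $\mathcal G$. This proves Theorem 1.2. ∎
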